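\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\title{Hydrostatics of the open asymmetric exclusion process\\ on the coexistence line in dimensions $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\negl}{O(N^{-\infty})}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proofof}[1]{\par\medskip\noindent\textbf{Proof of #1.}}{\hfill$\square$\par\medskip}

\begin{document}
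\maketitle

\begin{abstract}
We study the nearest-neighbor exclusion process in a slab of $\Z^d$, driven across the slab and coupled to a reservoir on each side. Bahadoran's hydrostatic theorem gives its stationary profile except on the coexistence line, where stationary entropy solutions are not unique. We determine the hydrostatic limit on this line in every dimension $d\geq2$. It is a single flat shock. The position of the shock, known to be uniform for $d=1$, has density $2\sin^2(\pi u)$ for $d=2$, and is the midpoint of the slab for $d\geq3$.
\end{abstract}

\section{Introduction}

A lattice gas driven between two reservoirs reaches a stationary state whose bulk density is selected by the boundaries. Popkov and Sch\"utz \cite{ps} proposed the following rule. If $f$ is the flux and $\lambda_a,\lambda_b$ are the left and right reservoir densities, then the bulk density minimizes $f$ on $[\lambda_a,\lambda_b]$ when $\lambda_a<\lambda_b$, and maximizes $f$ on $[\lambda_b,\lambda_a]$ otherwise. Bahadoran \cite{bah} proved this for attractive systems with product invariant measures, in a slab of any dimension. His proof rests on uniqueness of the stationary entropy solution, and requires the extremizer to be unique. For asymmetric exclusion this leaves out the coexistence line $\lambda_a=1-\lambda_b<1/2$. On that line a shock at any position is a stationary entropy solution, so the conservation law does not identify the limit.

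\medskip
In dimension one, the matrix solution \cite{dehp} leads to a uniformly distributed shock. Rigorous statements are given in \cite[Part III]{lig} for totally asymmetric jumps, and by Wang, Weso\l owski and Yang \cite{wwy} for partially asymmetric jumps. Schmid and Yang \cite{sy} recently obtained sharp approximations and fluctuations. These results use the exact solution, which has no known counterpart for $d\geq2$. We know of no earlier determination of the limit in that case.

\medskip
We remove the uniqueness hypothesis from the hydrostatic theorem of \cite{bah} for the nearest-neighbor exclusion process driven across the slab, in every dimension $d\geq2$. Unlike the rest of the phase diagram, the answer depends on the dimension. In the domain wall picture of \cite{ksks}, fluctuations of the boundary currents move the shock and the boundaries reflect it. For $d\geq 2$ the shock is an interface, which is also smoothed by transverse diffusion. For $d=2$ we show that, on transverse scale $N^2$ and time scale $N^4$, it behaves as a Gaussian interface between two hard walls. Its position then has the law of a Brownian motion conditioned to stay forever in $(0,1)$. For $d\geq3$ its fluctuations are $o(N)$, and symmetry puts it in the middle.

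\medskip
The main difficulty for $d=2$ is to show that the walls are hard. A wall at macroscopic distance from the shock must change the current by $o(N^{-3})$, which is far beyond the precision of a hydrodynamic limit. We obtain a superpolynomial bound by combining a weighted entropy with a functional of annihilating discrepancies. Several tools are borrowed. Coupling with equilibrium systems follows \cite{rez,bah}, and block estimates follow \cite{gpv,kl}. Spatially weighted entropies go back to \cite{fri}. Our quadratic functionals are in the spirit of Glimm's interaction potential \cite{gli}, and one step uses the inequality of Modica and Mortola \cite{mm}. The reflected interface used for comparison is a two-wall version of the model in \cite{fo}.

\medskip
We do not cover the whole class of \cite{bah}. The proof uses the fact that a discrepancy moves as a random walk in the transverse directions, which fails for an oblique drift or for general Misanthrope rates. We also need positive rates in both longitudinal directions, and for $d=2$ we exclude the corner $(\lambda_a,\lambda_b)=(0,1)$.

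\medskip
Section \ref{sec:results} defines the model and states the theorem. Section \ref{sec:proof} proves it, except for the law of the shock position when $d=2$. Section \ref{sec:walls} shows that the walls are hard, and Section \ref{sec:two} identifies that law. The boundary currents are studied in Appendix \ref{sec:noise}.

\section{The framework and results}\label{sec:results}

\textbf{Notation.} Sites of $\Omega_N=\{1,\ldots,N\}\times\Z^{d-1}$ are written $z=(x,y)$. A \emph{line} is the set of sites with a given $y$, and a \emph{column} is the set of sites with a given $x$. The discrete Laplacian $\Delta$ and the convolution $*$ act on $y$, and $h_t$ is the kernel of $e^{t\Delta}$. We write $\nu_\rho$ for the Bernoulli product measure of density $\rho$, and $\tau_z$ for shifts. Constants $C<\infty$ and $c_0>0$ may change from line to line, and do not depend on the size of the system.

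A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-n})$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Such bounds are always uniform in the times and sites involved.

\head{The model.} Fix $p>q>0$. Subject to the exclusion rule, a particle jumps by $e_1$ at rate $p$, by $-e_1$ at rate $q$, and by each of $\pm e_2,\ldots,\pm e_d$ at rate $1$. The reservoirs are those of \cite{bah}. At $(1,y)$, particles enter at rate $p\lambda_a$ and leave at rate $q(1-\lambda_a)$. At $(N,y)$, they enter at rate $q\lambda_b$ and leave at rate $p(1-\lambda_b)$. The flux across the slab is
\[
f(\rho)=\gamma\rho(1-\rho),\qquad \gamma=p-q .
\]
The process $(\eta_t)$ has a unique invariant measure $\nu^N$ (Lemma \ref{lem:basic}). Its empirical measure
$\alpha^N=N^{-d}\sum_z\eta(z)\delta_{z/N}$
is viewed as a Radon measure on $[0,1]\times\R^{d-1}$, with the vague topology.

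\head{Hydrostatic limit.} From now on
\[
\lambda_a=\lambda<1/2,\qquad\lambda_b=1-\lambda,\qquad \beta=\lambda_b-\lambda_a,\qquad f_*=f(\lambda_a)=f(\lambda_b).
\]
The shock at position $s$ is the profile $\rho_s(u)=\lambda_a\one_{\{u\leq s\}}+\lambda_b\one_{\{u>s\}}$.

\begin{theorem}\label{th:main}
Assume that $d=2$ and $0<\lambda<1/2$, or that $d\geq3$ and $0\leq\lambda<1/2$. Let $U$ have density $2\sin^2(\pi u)$ on $(0,1)$ if $d=2$, and let $U=1/2$ if $d\geq3$. Then, as $N\to\infty$:

\smallskip\noindent
(i) under $\nu^N$, $\alpha^N$ converges in law to $\rho_U(u_1)\,du_1\cdots du_d$;

\smallskip\noindent
(ii) for every local function $g$, the function $u\mapsto\nu^N[\tau_{(\lceil Nu\rceil,y)}g]$, which does not depend on $y$, converges in $L^1_{\rm loc}(0,1)$ to
\[
\Prob(U\geq u)\,\nu_{\lambda_a}(g)+\Prob(U<u)\,\nu_{\lambda_b}(g).
\]
\end{theorem}

\noindent\textbf{Remark.} The mean density profile is linear for $d=1$. By (ii), it is
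\[
\lambda+(1-2\lambda)\Big(u-\frac{\sin 2\pi u}{2\pi}\Big)
\]
for $d=2$, and a step at $1/2$ for $d\geq3$. Together with \cite{bah}, Theorem \ref{th:main} gives the hydrostatic limit of this model for every pair of reservoir densities if $d\geq3$, and for every pair other than $(0,1)$ if $d=2$.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Coupling with equilibrium systems}

Besides the slab, we use cylinders in which $\Z^{d-1}$ is replaced by $(\Z/W\Z)^{d-1}$. All processes are built from the same Poisson clocks, one for each oriented edge, including the edges to and from the reservoirs. Each ring of a reservoir edge carries an independent uniform mark, and the reservoir site counts as occupied if the mark is below its density. This coupling preserves order.

Fix $\lambda_c\in(\lambda,1/2)$. For $i\in\{a,b,c\}$, let $\xi^i$ be the process with both reservoirs at density $\lambda_i$. It leaves $\nu_{\lambda_i}$ invariant \cite[Lemma 3.1]{bah}. We always start with $\xi^a\leq\eta\leq\xi^b$ and $\xi^a\leq\xi^c\leq\xi^b$, and regard
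\[
\zeta=\eta-\xi^a,\qquad\zeta'=\xi^b-\eta,\qquad A=(\eta-\xi^c)^+,\qquad B=(\xi^c-\eta)^+
\]
as particle configurations. Note that $A\leq\zeta$. Inspection of one bond gives the following rules.
\begin{itemize}
\item Bulk moves conserve $\zeta$ and $\zeta'$. They also conserve $A$ and $B$, except that neighboring $A$ and $B$ particles annihilate when a clock between them rings.
\item The left reservoir creates no $\zeta$ or $A$ particle. The right reservoir creates no $\zeta'$ particle.
\item The transverse part of the generator maps $g(z)$ to $\Delta g(z)$ for $g=\eta,\zeta,\zeta'$, and to at most $\Delta g(z)$ for $g=A,B$.
\end{itemize}
We write $j^g(z)$ for the rate of jumps of $g$ particles from $z$ to $z+e_1$, minus the rate of the reverse jumps. By \emph{symmetry} we mean exchanging particles with holes and $x$ with $N+1-x$. This preserves the dynamics of $\eta$ and exchanges $\zeta$ with $\zeta'$. Finally, put
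\[
m(y)=\sum_x\zeta(x,y),\qquad m'(y)=\sum_x\zeta'(x,y),\qquad
X(y)=\frac1\beta\Big(\lambda_b-\frac1N\sum_x\eta(x,y)\Big).
\]
Thus $X(y)$ is the position of the shock that has the mass of line $y$. Call an initial law \emph{standard} if each $\xi^i_0$ has law $\nu_{\lambda_i}$. In that case, at each time, w.o.p.
\begin{equation}\label{eq:mass}
m'(y)=\beta NX(y)+o(N),\qquad m(y)+m'(y)=\beta N+o(N).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $P_t$ be the semigroup for any reservoir densities, and let $F(\eta)=\sum_x\varphi(x)\eta(x,0)$ with $0\leq\varphi\leq1$.

\smallskip\noindent
(i) If $\eta,\eta'$ differ only at $(x,y)$, then
$|P_tF(\eta)-P_tF(\eta')|\leq h_t(y)\wedge2\exp(-te^{-CN})$.

\smallskip\noindent
(ii) The coupled process and each of its components have a unique invariant law. The joint law is ordered and standard. As $W\to\infty$, the law on the cylinder converges to the law on the slab.

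\smallskip\noindent
(iii) Let $d=2$, $t\leq N^{1.1}$ and $W\geq\sqrt t$. From any initial configuration, w.o.p. $|F(\eta_t)-\E F(\eta_t)|\leq N^{4/5}$.

\smallskip\noindent
(iv) Let $d=2$ and $N\leq T\leq N^3$. Close a band of consecutive lines into a cylinder, keeping its clocks and initial state. Let $t\leq T$, and take a line at distance at least $\frac14\sqrt T\log N$ from the edges of the band. Then w.o.p. the cylinder and slab processes agree on this line at time $t$.
\end{lemma}

\begin{proofof}{Lemma \ref{lem:basic}}
A single discrepancy jumps at rate $1$ in each transverse direction, whatever its environment. It jumps at a rate in $[q,p]$ in each longitudinal direction, and dies on reaching a reservoir. In any time interval of length $N$ it dies with probability at least $e^{-CN}$. This proves (i). Summing over initial sites shows that the processes started full and empty agree at a given site with probability tending to $1$ as $t\to\infty$. This gives uniqueness, from which the rest of (ii) follows.

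By (i), the martingale $P_{t-s}F(\eta_s)$ has jumps at most $1$ and bracket at most $CN\int_0^t\sum_yh_s(y)^2ds\leq CN\sqrt t$. Bernstein's inequality for martingales gives (iii). In (iv), the expected number of disagreements on a line vanishes initially, is at most $N$, and is a subsolution of the heat equation away from the edges. So it is at most $N$ times the probability that a random walk reaches an edge by time $T$.
\end{proofof}

\noindent\textbf{Dirichlet forms.} For a law $\mu$ on a finite set of sites, put
\[
D_{ij}=\sum_\eta\big(\sqrt{\mu(\eta^{ij})}-\sqrt{\mu(\eta)}\big)^2,
\]
where $\eta^{ij}$ is $\eta$ with the values at $i,j$ exchanged. This exchange moves $\mu$ by at most $\sqrt{D_{ij}}$ in total variation. Taking a marginal on a set containing $i,j$ does not increase $D_{ij}$. If $b$ runs over the bonds of a path from $i$ to $j$, then $\sqrt{D_{ij}}\leq2\sum_b\sqrt{D_b}$. If $|G(\eta^{ij})-G(\eta)|\leq\delta$, symmetrization and the Schwarz inequality give
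\begin{equation}\label{eq:ibp}
\mu\big[G\,(\eta(i)-\eta(j))\big]\leq\sqrt{\mu(G^2)D_{ij}}+2\delta .
\end{equation}

On a cylinder, let $g$ be the density of the law of $\eta_t$ with respect to $\nu_\rho$, where $0<\rho<1$, and let $\mathcal L$ be the generator. From
\begin{equation}\label{eq:log}
\log s\leq s-1-(\sqrt s-1)^2
\end{equation}
we see that the relative entropy has derivative at most $\nu_\rho(\mathcal Lg)-c_0\sum_bD_b$. In $\nu_\rho(\mathcal Lg)$, the bond $(z,z+e_1)$ contributes $\gamma\E[\eta(z+e_1)-\eta(z)]$, a transverse bond contributes $0$, and a reservoir edge contributes $O(1)$. The initial entropy is at most $CNW^{d-1}$. Hence, for any initial law and any reservoir densities,
\begin{equation}\label{eq:dirichlet}
\frac1T\int_0^T\sum_bD_b\,dt\leq CW^{d-1},\qquad T\geq N .
\end{equation}

\subsection{Average interaction inequality}

Let $K_\ell$ be a symmetric probability kernel in $y$, obtained by discretizing a fixed smooth function at scale $\ell$. We take it supported in $|y|_\infty\leq2\ell$, and at least $c_0\ell^{1-d}$ on $|y|_\infty\leq\ell$. Fix $0<\kappa\leq1/200$ and put
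\[
T=N^{1+\kappa},\qquad r=\lfloor N^{1/3}\rfloor,\qquad\ell=\lfloor N^{1/2+\kappa/4}\rfloor .
\]
For a field $g$, let $\bar g(z)=r^{-1}\sum_{n=0}^{r-1}g(z+ne_2)$. On a cylinder, let $\av g$ be the average of $\E g_t(z)$ over $t\in[0,T]$ and over the sites where $g$ is defined. Set
\[
\dev=\sum_{i\in\{a,b,c\}}\big(|\bar\xi^i-\lambda_i|+|\bar\jmath^{\,\xi^i}-f(\lambda_i)|\big),\qquad
Z(x,y)=\frac1N\sum_{x'>x}K_\ell*\zeta'(x',y),
\]
and $J_t(z)=\E j_t^\zeta(z)$. For a standard initial law, Hoeffding's inequality shows that $\dev_t(z)\leq\frac12N^{-1/7}$ w.o.p.

The theorem follows from two propositions. The first says that few $\zeta$ particles lie to the left of $\zeta'$ particles. The second locates the shock.

\begin{proposition}\label{prop:interaction}
On a cylinder with $W\geq10\ell$, take any ordered initial law for which $\av\dev\leq N^{-1/7}$. Then, with $J^-$ the negative part of $J$,
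\[
\av{J^-}\leq CN^{-1/7},\qquad\av{\zeta Z}\leq CN^{-\kappa/8}.
\]
\end{proposition}

\begin{proposition}\label{prop:position}
Under $\nu^N$, $X(0)$ converges in law to $U$, and
\[
\sup_{|y|\leq N^{3/2}}\E|X(y)-X(0)|\longrightarrow0 .
\]
\end{proposition}

\begin{proofof}{Theorem \ref{th:main}}
Apply Proposition \ref{prop:interaction} to the stationary law and let $W\to\infty$. Let $\mathcal C$ be a transverse cube of side $\ell$, and let $g^{\mathcal C}$ denote the average of $g$ over $y\in\mathcal C$. The lower bound on $K_\ell$ gives
\[
\E\,N^{-2}\sum_{x<x'}\zeta^{\mathcal C}(x)\,\zeta'^{\mathcal C}(x')\longrightarrow0 .
\]
W.o.p., $\zeta^{\mathcal C}+\zeta'^{\mathcal C}=\beta+o(1)$ in every column. By \eqref{eq:mass}, the two numbers
\[
N^{-1}\sum_{x\leq NX^{\mathcal C}}\zeta^{\mathcal C}(x),\qquad N^{-1}\sum_{x>NX^{\mathcal C}}\zeta'^{\mathcal C}(x)
\]
therefore differ by $o(1)$. Their product tends to $0$ in mean, so both do.

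For cubes within distance $O(N)$ of the origin, Proposition \ref{prop:position} allows us to replace $X^{\mathcal C}$ by $X(0)$. Thus, outside a vanishing fraction of sites, $\eta=\xi^a$ to the left of $NX(0)$ and $\eta=\xi^b$ to its right. The law of large numbers for $\xi^a$ and $\xi^b$ gives, for local $g$,
\[
\E\,\frac1N\sum_x\Big|\frac1{|\mathcal C|}\sum_{y\in\mathcal C}\tau_{(x,y)}g(\eta)-\nu_{\rho_{X(0)}(x/N)}(g)\Big|\longrightarrow0,
\]
uniformly over these cubes. Since $X(0)$ converges in law to $U$, both assertions follow.
\end{proofof}

\begin{proofof}{Proposition \ref{prop:interaction}}
Write $u=\bar\eta$. By \eqref{eq:dirichlet}, the average of $D_{z,z+z'}$ over $t$ and $z$ is at most $C|z'|^2/N$.

\step{Step 1: only two densities occur.}
Two exchanges of length at most $r+1$ carry the ends of the bond $(z,z+e_1)$, in either order, to any two distinct sites of the segment defining $u(z)$. Averaging over these sites gives
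\[
\av{|\E j^\eta-\E f(u)|}\leq C(rN^{-1/2}+r^{-1})\leq CN^{-1/6}.
\]
The same holds for $\xi^a$. Moreover,
\[
f(u)-f_*=\gamma(u-\lambda_a)(\lambda_b-u)=\gamma\bar\zeta\bar\zeta'+O(\dev).
\]
Hence $\av{|J-\gamma\E\bar\zeta\bar\zeta'|}\leq CN^{-1/7}$, which proves the first assertion.

Let $\varphi$ be nonincreasing with $\varphi(N)=0$, and put $M_\varphi(t,y)=\E\sum_x\varphi(x)\zeta_t(x,y)$. The coupling rules give
\begin{equation}\label{eq:sub}
\partial_tM_\varphi\leq\Delta M_\varphi-\sum_{x<N}\big(\varphi(x)-\varphi(x+1)\big)J_t(x,y).
\end{equation}
The choice $\varphi=1-x/N$ yields $\av J\leq CN/T$. Therefore
\begin{equation}\label{eq:mix}
\av{\bar\zeta\bar\zeta'}\leq CN^{-\kappa}.
\end{equation}

\step{Step 2: the density is constant on the transverse scale $\ell$.}
Let $u'=u(\cdot+z')$ with $|z'|\leq r$. Apply \eqref{eq:ibp} to $G=u-u'$, pairing corresponding sites of the two segments. If the segments overlap, pass through a third one. We get
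\begin{equation}\label{eq:twoblock}
\av{(u-u')^2}\leq C(r^{-1}+r^2/N)\leq CN^{-1/3}.
\end{equation}
Let $\Phi(u)=\int_0^u|(s-\lambda_a)(\lambda_b-s)|\,ds$. Then
\[
c_0(u-u')^2\leq|\Phi(u)-\Phi(u')|\leq C(\bar\zeta\bar\zeta'+\dev)|u-u'|+C(u-u')^2 .
\]
By \eqref{eq:mix} and \eqref{eq:twoblock}, $\av{|\Phi(u)-\Phi(u')|}\leq CN^{-\kappa/2-1/6}$. A transverse shift of length $O(\ell)$ is a sum of $O(\ell/r)$ such shifts. For it we obtain $\av{|\Phi(u)-\Phi(u')|}\leq CN^{-\kappa/4}$, and so $\av{|u-u'|}\leq CN^{-\kappa/8}$. In a sum against $K_\ell$, replacing a field by its segment average costs $O(r/\ell)$. With \eqref{eq:mix}, this gives
\begin{equation}\label{eq:diag}
\av{\zeta\,K_\ell*\zeta'}\leq CN^{-\kappa/8}.
\end{equation}

\step{Step 3: the two densities are ordered.}
On a bond without $\zeta$ particles, $j^A=0$. On a bond without $\zeta'$ particles, $j^A=j^{\xi^b}-j^{\xi^c}$. Use the first fact where $\bar\zeta\leq\bar\zeta'$, and the second elsewhere. Since $\bar\zeta\wedge\bar\zeta'\leq C(\bar\zeta\bar\zeta'+\dev)$, the estimates \eqref{eq:mix} and \eqref{eq:twoblock}, the latter with $z'=e_1$, give
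\begin{equation}\label{eq:jA}
\av{|\bar\jmath^{\,A}+V_0\bar\zeta|}\leq CN^{-\kappa},\qquad V_0=\frac{f(\lambda_c)-f_*}\beta>0 .
\end{equation}
Consider $Q=\sum_z(x/N)A(z)Z(z)$, which lies in $[0,NW^{d-1}]$. Reservoir moves and removals of $A$ particles do not increase $Q$. Transverse moves contribute at most $C\ell^{-2}$ per site to $\mathcal LQ$.

For a longitudinal move, we update $A$ first and $\zeta'$ second. A jump of an $A$ particle from $z$ to $z+e_1$ changes $Q$ by
\[
\frac1N\Big(Z(z)-\frac{x+1}NK_\ell*\zeta'(z+e_1)\Big),
\]
and the reverse jump changes it by the opposite amount. A jump of a $\zeta'$ particle from $z$ increases $Q$ by at most $N^{-1}(K_\ell*\zeta(z)+K_\ell(0))$. Integrating $\E\mathcal LQ$ over $[0,T]$, we find
\[
-\av{j^AZ}\leq C\big(N/T+N/\ell^2+K_\ell(0)+\av{\zeta\,K_\ell*\zeta'}\big).
\]
Since $Z$ is $C/\ell$-Lipschitz in $y$, the second assertion follows from \eqref{eq:diag} and \eqref{eq:jA}.
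\end{proofof}

\subsection{Proof of Proposition \ref{prop:position} for $d\geq3$}

By symmetry and uniqueness, $\E X(y)=1/2$. So it suffices to show that $F=\sum_x\eta(x,0)$ has variance $o(N^2)$. We compute with the invariant law $\mu$ of a cylinder, and let $W\to\infty$ before $N\to\infty$. Let $F_t=P_tF$, and let $\Gamma(G)$ be the sum over all moves of the rate times the squared increment of $G$. By Lemma \ref{lem:basic}(i),
\[
\mathrm{Var}_\mu F=\int_0^\infty\mu\Gamma(F_t)\,dt,\qquad
\Gamma(F_t)\leq CN\big(h_{2t}(0)\wedge\exp(-te^{-CN})\big).
\]
Times beyond $t_1=e^{C'N}$ contribute $O(1)$ if $C'$ is large. For $d\geq4$, $h_{2t}(0)$ is integrable on $\Z^{d-1}$, and the variance is $O(N)$. For $d=3$ the same bound gives $O(N^2)$, which we now improve.

Fix $n\geq2$, and a cube $\Lambda$ of side $n$ that avoids the columns $1$ and $N$. Let $\Pi$ be the average over permutations of the sites of $\Lambda$, and put $G_t=F_t-\Pi F_t$. Let $\pi_t$ be the maximum of $h_t$ over the lines that meet or neighbor $\Lambda$. Then $|G_t|\leq n^3\pi_t$. Moves that do not touch $\Lambda$ commute with $\Pi$. Writing $\mathcal L_b$ for the generator of the bond $b$, we get
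\begin{equation}\label{eq:comm}
\frac d{dt}\mu(G_t^2)=-\mu\Gamma(G_t)+2\sum_{b\cap\Lambda\neq\emptyset}\mu\big[G_t\,(\mathcal L_b\Pi-\Pi\mathcal L_b)F_t\big].
\end{equation}
Here $\Gamma(G_t)\geq\Gamma_\Lambda(F_t)$, the part of $\Gamma(F_t)$ due to bonds inside $\Lambda$. Also $|(\mathcal L_b\Pi-\Pi\mathcal L_b)F_t|\leq C\pi_t$.

In the last sum of \eqref{eq:comm}, replace $\mu$ by $\mu\Pi$. This costs at most $C_n\pi_t^2\sqrt{D_\Lambda}$, where $D_\Lambda=\sum_{b\subset\Lambda}D_b$. Now condition on the configuration outside $\Lambda$ and on the number of particles inside. Then $G_t$ has mean zero. For $b\subset\Lambda$ the commutator term is constant, so it contributes nothing. If $b\cap\Lambda=\{i\}$, it depends only on $\eta(i)$. The conditional laws given $\eta(i)=0$ and $\eta(i)=1$ can be coupled so as to differ by one exchange. Each of these $O(n^2)$ bonds thus contributes $O(\pi_t^2)$, and
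\[
\mu\Gamma_\Lambda(F_t)\leq-\frac d{dt}\mu(G_t^2)+\big(Cn^2+C_n\sqrt{D_\Lambda}\big)\pi_t^2 .
\]
We sum this over $\Lambda$, using three facts.
\begin{itemize}
\item Outside $O(n)$ columns, each bond lies in at least $n^3/2$ cubes.
\item By \eqref{eq:dirichlet} and transverse shift invariance, the sum of $\sqrt{D_\Lambda}$ over longitudinal positions is at most $C_n\sqrt N$.
\item On $\Z^2$, the sum of $\pi_t^2$ over transverse positions is at most $C/t$ for $t\geq n^2$. Indeed, $h_t$ is a product of two unimodal kernels bounded by $C/\sqrt t$.
\end{itemize}
Integration over $[n^2,t_1]$ gives
\[
\mathrm{Var}_{\nu^N}F\leq C_nN+\big(CN/n+C_n\sqrt N\big)\log t_1 .
\]
Thus $\limsup N^{-2}\mathrm{Var}_{\nu^N}F\leq C/n$ for every $n$.\hfill$\square$

\section{The walls act only on contact}\label{sec:walls}

In the rest of the paper, $d=2$ and $\lambda>0$.

\begin{proposition}\label{prop:contact}
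For every $\eps>0$, in the stationary state of the slab,
\[
\Prob\big(\zeta(1,0)=1,\ m'(0)\geq\eps N\big)=\negl .
\]
\end{proposition}

We first show that $\zeta$ particles are sparse near the wall, and then that none of them reaches it.

\begin{lemma}\label{lem:sparse}
Let $0<\kappa\leq1/200$, $T=N^{1+\kappa}$, $W=\lceil\sqrt T\log N\rceil$ and $\eps>0$. Take a standard initial law on the cylinder of width $W$.

\smallskip\noindent
(i) For each $t\leq T$, w.o.p. $|m'_t-h_t*m'_0|\leq\eps N$ on all lines.

\smallskip\noindent
(ii) Suppose that w.o.p. $m'_0\geq\eps N$ on all lines. Then for each $t\in[3T/4,T]$, w.o.p. $\sum_{x\leq\eps N/8}\zeta_t(x,y)\leq N^{1-\kappa/9}$ for all $y$.
\end{lemma}

\begin{lemma}\label{lem:clean}
Let $\sqrt N\leq W\leq N$, $0<\eps<1$ and $0<\theta<1/4$, and take a standard initial law. Suppose that for each $t\leq N$, w.o.p. $\sum_{x\leq\eps N}\zeta_t(x,y)\leq N^{1-3\theta}$ for all $y$. Then, at time $N$, $\E\zeta(1,0)=\negl$.
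\end{lemma}

\begin{proofof}{Proposition \ref{prop:contact}}
We may take $\eps<\beta$. Let $(T_1,W_1)$ and $(T_2,W_2)$ be the parameters of Lemma \ref{lem:sparse} for $\kappa=1/200$ and $\kappa=1/400$. For $|y|\leq W_2$, the kernels $h_{T_1}$ and $h_{T_1-T_2}(y+\cdot)$ are at $\ell^1$ distance $o(1)$. By Lemmas \ref{lem:sparse}(i) and \ref{lem:basic}(iv), the stationary slab process satisfies w.o.p.
\[
m'_{T_1-T_2}(y)\geq m'_{T_1}(0)-\eps N/2,\qquad|y|\leq W_2 .
\]
Shift time and use Lemma \ref{lem:basic}(iv) again. It remains to show that, on the cylinder of width $W_2$ with a standard initial law, the event
\[
\{\min_ym'_0(y)\geq\eps N/2,\ \zeta_{T_2}(1,0)=1\}
\]
has negligible probability. When its first condition fails, replace $\eta_0$ by $\xi_0^a$. The new initial law is standard, and satisfies that condition w.o.p. Apply Lemma \ref{lem:sparse}(ii), and then Lemma \ref{lem:clean} on the time interval $[T_2-N,T_2]$.
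\end{proofof}

\begin{proofof}{Lemma \ref{lem:sparse}}
Condition on the initial state. By Markov's inequality, w.o.p. the conditional law satisfies $\av\dev\leq N^{-1/7}$, so that Proposition \ref{prop:interaction} applies to it. In this proof, $M_\varphi$ and $\av\cdot$ refer to the conditional law.

Let $\varphi$ take values in $[0,1]$, be nonincreasing and $O(1/N)$-Lipschitz, and vanish at $N$. The positive part of the source term in \eqref{eq:sub} is bounded, and its integral over $t$ and $y$ is at most $CWTN^{-1/7}$. In Duhamel's formula, use boundedness during the last $N^{11/12}$ time units, and $h_s\leq Cs^{-1/2}$ before that. Since $N^{-11/24}WTN^{-1/7}=o(N^{11/12})$, we obtain
\begin{equation}\label{eq:duhamel}
M_\varphi(t,\cdot)\leq h_{t-s}*M_\varphi(s,\cdot)+CN^{11/12},\qquad s\leq t\leq T .
\end{equation}
Take $\varphi=1$ except on the last $\eps N/4$ columns. With Lemma \ref{lem:basic}(iii), this gives $m_t\leq h_t*m_0+\eps N/2$ w.o.p. The symmetric argument gives the same bound for $m'$. Now (i) follows from \eqref{eq:mass}.

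In the setting of (ii), part (i) shows that at each time, w.o.p. $m'\geq\eps N/2$ on all lines. On this event $Z\geq\eps/4$ for $x\leq\eps N/4$. By Proposition \ref{prop:interaction} and Markov's inequality, w.o.p. the conditional law satisfies
\[
\av{\zeta\one_{\{x\leq\eps N/4\}}}\leq CN^{-\kappa/8}.
\]
Let $\varphi$ decrease from $1$ at $\eps N/8$ to $0$ at $\eps N/4$. There is then a time $s\leq T/2$ with $\sum_yM_\varphi(s,y)\leq CWN^{1-\kappa/8}$. For $t\geq3T/4$, \eqref{eq:duhamel} gives $M_\varphi(t,y)\leq CN^{1-\kappa/8}\log N$. Lemma \ref{lem:basic}(iii) completes the proof.
\end{proofof}

\begin{proofof}{Lemma \ref{lem:clean}}
At densities below $1/2$, entropy relative to $\nu_\lambda$ is carried away from the left wall. We control the higher densities by $A$ particles, and the $A$ particles by entropy production. Put
\[
\omega=N^{-1}\log^2N,\qquad w_x=e^{-\omega x},\qquad k=\lceil(\log N)^{3/4}\rceil .
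\]
In the weighted sums below, columns $x\geq\eps N/2$ make a negligible contribution. Let $\Lambda_z=z+\{0,\ldots,k-1\}^2$, and let $g[\Lambda]$ be the average of $g$ on $\Lambda$. For fixed $\delta>0$, w.o.p. $|\xi^c[\Lambda_z]-\lambda_c|\leq\delta$.

Consider the marginal of $\eta_t$ on the columns up to $x\wedge N$. Let $H_x$ be its entropy relative to $\nu_\lambda$, and let $D_b^x$ be its Dirichlet forms. With $x(b)$ the leftmost column of the bond $b$, define
\[
\mathcal H=\sum_{x<N}w_xH_x,\qquad
\mathcal D=\sum_bw_{x(b)}D_b^{x(b)+k},\qquad
\mathcal A=\sum_zw_x\E A(z).
\]

\step{Step 1: weighted entropy.} We claim that
\begin{equation}\label{eq:H}
\mathcal H'\leq-c_0\omega\mathcal H-c_0\omega^{-1}\mathcal D+C\mathcal A+\negl .
\end{equation}
For $z=(x,y)$, let $\mathcal G_z$ be generated by the values of $\eta$ in the columns up to $x$, except $\eta(z)$. Set
\[
v_z=\E[\eta(z)|\mathcal G_z],\qquad
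\tilde v_z=\E[\eta(z+e_1)|\mathcal G_z],\qquad
\chi_z=\mathrm{Cov}\big(\eta(z),\eta(z+e_1)|\mathcal G_z\big),
\]
and $s(v)=\log\frac{v(1-\lambda)}{\lambda(1-v)}$. In $H'_x$, apply \eqref{eq:log} to the left reservoir and to the bonds within the columns up to $x$. The linear terms telescope to $\gamma\sum_y\E(\eta(x,y)-\lambda)$. Adding a particle at $z$ changes the logarithm of the marginal density by $s(v_z)$. Hence
\begin{equation}\label{eq:Hx}
H_x'\leq-c_0\sum_bD_b^x+\sum_y\E\Theta_{(x,y)},\qquad
\Theta_z=\gamma(v_z-\lambda)-s(v_z)\E[j^\eta(z)|\mathcal G_z].
\end{equation}
Fix $\lambda_c<\lambda'<\lambda''<1/2$. Dropping the index $z$, we have
\begin{equation}\label{eq:Theta}
\Theta\leq-c_0(v-\lambda)^2+C(v-\tilde v)^2+C\chi^2+C\one_{\{v>\lambda''\}} .
\end{equation}
To check this, put $e=|v-\tilde v|+|\chi|$. The conditional current equals $f(v)+O(e)$, and lies in $[-q(1-v),pv]$. For $v\leq\lambda''$,
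\[
\gamma(v-\lambda)-s(v)f(v)=-\int_\lambda^vf'(\rho)s(\rho)\,d\rho\leq-c_0(v-\lambda)^2 .
\]
For $\lambda/2\leq v\leq\lambda''$, the remaining error is at most $C|v-\lambda|e$. For $v<\lambda/2$, it is at most $C|s(v)|(v\wedge e)\leq C\sqrt e$. Young's inequality absorbs it in both cases. For $v>\lambda''$, $\Theta$ is bounded above. This proves \eqref{eq:Theta}.

Let $a_z=\E(v_z-\lambda)^2$ and $a=\sum_zw_xa_z$. We estimate the last three terms of \eqref{eq:Theta}. If $z'$ lies to the right of column $x$, then \eqref{eq:ibp} with $\delta=0$ gives
\begin{equation}\label{eq:cond}
\E\big(v_z-\E[\eta(z')|\mathcal G_z]\big)^2\leq D_{zz'},
\end{equation}
computed in the marginal up to the column of $z'$. In particular, $\sum_zw_x\E(v_z-\tilde v_z)^2\leq\mathcal D$.

Next, $\mathcal G_{z+e_1}$ contains both $\mathcal G_z$ and $\eta(z)$. Orthogonality of martingale increments gives
\[
a_{z+e_1}\geq\E(\tilde v_z-\lambda)^2+\E\frac{\chi_z^2}{v_z(1-v_z)} .
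\]
It follows that $\E\chi_z^2\leq a_{z+e_1}-a_z+2\big(a_z\E(v_z-\tilde v_z)^2\big)^{1/2}$. The weighted sum almost telescopes:
\[
\sum_zw_x\E\chi_z^2\leq(e^\omega-1)a+2\sqrt{a\mathcal D}+\negl .
\]

Finally, average \eqref{eq:cond} over $z'\in\Lambda=\Lambda_{z+e_1}$, and use $\eta[\Lambda]\leq\lambda'+A[\Lambda]+\one_{\{\xi^c[\Lambda]>\lambda'\}}$. Markov's inequality yields
\[
\sum_zw_x\Prob(v_z>\lambda'')\leq Ck^2\mathcal D+C\mathcal A+\negl .
\]
Since $D_b^x$ increases with $x$, we have $\sum_xw_x\sum_bD_b^x\geq c_0\omega^{-1}\mathcal D-\negl$. Summing \eqref{eq:Hx}, we obtain
\[
\mathcal H'\leq-c_0a-c_0\omega^{-1}\mathcal D+C\mathcal A+\negl .
\]
The chain rule and convexity of entropy give $H_x-H_{x-1}\leq C\sum_ya_{(x,y)}$. Therefore $\omega\mathcal H\leq Ca$, and \eqref{eq:H} follows.

\step{Step 2: $A$ particles drift right unless they pass $B$ particles.}
Let $L=\lfloor N^{1-2\theta}\rfloor$ and $K=K_\ell$, where now $\ell=\lfloor N^{(1-\theta)/2}\rfloor$. Then
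\begin{equation}\label{eq:scales}
\omega L\to0,\qquad L/\ell^2\to0,\qquad\omega k^2\ell^2\to0 .
\end{equation}
Let $\psi$ vanish outside $[0,k+L]$, equal $1$ at $k$, and be affine on $[0,k]$ and on $[k,k+L]$, with $\psi(0)=\psi(k+L)=0$. Taking $B=0$ beyond column $N$, define
\[
G(z)=\frac1{\lambda_c-\lambda}\sum_n\psi(n)\,K*B(z+ne_1),\qquad
R(z)=\frac1k\sum_{n=0}^{k-1}K*B(z+ne_1),
\]
\[
\mathcal Q=\E\sum_zw_xA(z)\big(\omega^{-1}+G(z)\big).
\]
As $0\leq G\leq CL$, we have $\mathcal A\leq\omega\mathcal Q\leq2\mathcal A$.

Away from $\zeta$ particles, $B=\xi^c-\xi^a$ and $j^B=j^{\xi^c}-j^{\xi^a}$. By the hypothesis, the following holds w.o.p. on every interval of $L$ sites of a line, to the left of $\eps N$. The average of $B$ is $\lambda_c-\lambda+o(1)$, and the average of $j^B$ is $f(\lambda_c)-f(\lambda)+o(1)$. On this event, for $x\leq\eps N/2$, the moves contribute as follows.
\begin{itemize}
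\item We have $G(z+e_1)-G(z)=1+o(1)-R(z+e_1)/(\lambda_c-\lambda)$. The term $1$ cancels the change in $w_x\omega^{-1}$. So a longitudinal jump of an $A$ particle from $z$ increases its summand by at most $w_x(o(1)+CR(z))$.
\item Longitudinal jumps of $B$ particles give $G(z)$ the drift
\[
\frac1{\lambda_c-\lambda}\sum_n\big(\psi(n+1)-\psi(n)\big)K*j^B(z+ne_1)\leq-V+o(1)+CR(z),
\]
where $V=(f(\lambda_c)-f(\lambda))/(\lambda_c-\lambda)>0$.
\item The transverse Laplacians contribute at most $Cw_xL/\ell^2$ for each $A$ particle.
\item The annihilation of an $A$ particle in column $x$ yields a further decrease of at least $w_x\omega^{-1}$.
\item Moves of the left reservoir do not increase the sum.
\end{itemize}
Let $\mathcal N$ be the expected rate of annihilations, weighted by $w_x$. We have shown that
\begin{equation}\label{eq:Q}
\mathcal Q'\leq-\frac V2\mathcal A+C\sum_zw_x\E[A(z)R(z)]-\omega^{-1}\mathcal N+\negl .
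\end{equation}

\step{Step 3: passing costs entropy or causes annihilation.}
Up to a deterministic $o(1)$, $R(z)$ is the $K$-average of $B[\Lambda_{z'}]$ over the sites $z'$ in the column of $z$ for which $\Lambda_{z'}\cap\Lambda_z=\emptyset$. Let $n(z)$ be the indicator that $\Lambda_z$ contains both an $A$ and a $B$ particle. Fix $\delta>0$. If $\xi^c$ has density within $\delta$ of $\lambda_c$ in both blocks, then
\begin{equation}\label{eq:cases}
A(z)B[\Lambda_{z'}]\leq3\delta A(z)+n(z)+n(z')+\one_{\{\eta[\Lambda_z]-\eta[\Lambda_{z'}]\geq\delta\}} .
\end{equation}
Indeed, suppose that $A(z)=1$, $B[\Lambda_{z'}]>3\delta$ and $n(z)=n(z')=0$. Then $\eta[\Lambda_z]\geq\lambda_c-\delta$ and $\eta[\Lambda_{z'}]\leq\lambda_c-2\delta$.

Let $\mu$ be the marginal of $\eta$ on the two blocks. Pair their corresponding sites $i,i'$, and average $\sqrt\mu$ over the group generated by these $k^2$ commuting exchanges. The result is at squared $\ell^2$ distance at most $\frac14\sum_iD_{ii'}$ from $\sqrt\mu$. Its square is invariant under the exchanges and has mass at most $1$. By Hoeffding's inequality, the last event in \eqref{eq:cases} has probability at most
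\[
2e^{-\delta^2k^2/2}+\sum_{i\in\Lambda_z}D_{ii'} .
\]
Averaged over $z'$ and summed over $z$ with the weights, this is at most $Ck^2\ell^2\mathcal D+\negl$. Put $\mathcal M=\sum_zw_x\E n(z)$. For small $\delta$, \eqref{eq:Q} becomes
\begin{equation}\label{eq:Q2}
\mathcal Q'\leq-\frac V4\mathcal A+Ck^2\ell^2\mathcal D+C\mathcal M-\omega^{-1}\mathcal N+\negl .
\end{equation}

If $n(z)=1$, take a closest pair of $A$ and $B$ particles in $\Lambda_z$. A shortest path between them has length less than $2k$, and contains no other $A$ or $B$ particle. Since $q>0$, a suitable sequence of rings carries the $A$ particle along this path and annihilates it. With probability at least $k^{-Ck}=N^{-o(1)}$, these are the only rings on edges touching the path during the next unit of time. Hence
\begin{equation}\label{eq:ann}
\mathcal M(t)\leq N^{o(1)}\int_t^{t+1}\mathcal N(s)\,ds .
\end{equation}
We also have the trivial bound $\mathcal M\leq Ck^2\mathcal A\leq Ck^2\omega\mathcal Q$.

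\step{Step 4: conclusion.}
Let $\Xi=\mathcal H+C_1\mathcal Q$, with $C_1$ a large constant. By \eqref{eq:H}, \eqref{eq:scales} and \eqref{eq:Q2},
\[
\Xi'\leq-c_0\omega\Xi+C\mathcal M-\omega^{-1}\mathcal N+\negl .
\]
Multiply by $e^{c_0\omega t}$ and integrate. By \eqref{eq:ann}, the term $\omega^{-1}\mathcal N$ absorbs $C\mathcal M$, except during the last unit of time. There we use the trivial bound. Thus $\Xi_*=\sup_{t\leq N}e^{c_0\omega t}\Xi(t)$ satisfies
\[
\Xi_*\leq\Xi(0)+Ck^2\omega\,\Xi_*+e^{c_0\omega N}\negl .
\]
Now $\Xi(0)$ is polynomially bounded, $k^2\omega\to0$, and $\omega N=\log^2N$. So $\Xi(N)$ is negligible, and hence so is $H_1$ at time $N$. By Pinsker's inequality, $\E\zeta(1,0)=\E\eta(1,0)-\lambda$ is negligible.
\end{proofof}

\section{Proof of Proposition \ref{prop:position} for $d=2$}\label{sec:two}

\subsection{The equation of the interface}

Consider the stationary coupled process on the slab. Let $I^a(t,y)+f_*t$ be the net number of $\xi^a$ particles that enter at $(1,y)$ during $[0,t]$. Let $I^b(t,y)+f_*t$ be the net number of $\xi^b$ particles that leave at $(N,y)$, and put $I=I^b-I^a$. Let $Y^a$ count the $\zeta$ particles removed on the left, and $Y^b$ the $\zeta'$ particles removed on the right. Conservation of mass gives
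\begin{equation}\label{eq:X}
dX=\Delta X\,dt+\frac1{\beta N}\big(dI+dM+dY^a-dY^b\big),
\end{equation}
where $M$ is the martingale due to transverse jumps. Define
\[
S(t,\cdot)=\frac1{\beta N}\int_0^th_{t-s}*(dI+dM)(s,\cdot).
\]
Fix $\eps>0$ and an integer $T$. W.o.p., for all $t\leq TN^4$ and $|y|\leq N^{10}$,
\begin{equation}\label{eq:walls}
\begin{gathered}
-\eps\leq X\leq1+\eps,\\
Y^a\text{ jumps only where }X\leq\eps,\qquad Y^b\text{ jumps only where }X\geq1-\eps .
\end{gathered}
\end{equation}
Indeed, by \eqref{eq:mass}, Proposition \ref{prop:contact}, symmetry and stationarity, the expected number of rings at which one of these conditions fails is negligible.

We rescale functions of $(t,y)$ by setting $t=N^4\tau$ and $y=\lfloor N^2v\rfloor$, and use the norm
\[
\|F\|_T=\sup_{\tau\leq T,\,v\in\R}e^{-|v|}|F(\tau,v)| .
\]
Let $\mathcal S$ be the solution of $\partial_\tau\mathcal S=\partial_v^2\mathcal S+\dot{\mathcal W}$ started from $0$, where $\dot{\mathcal W}$ is space-time white noise. The next lemma is proved in Appendix \ref{sec:noise}.

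\begin{lemma}\label{lem:noise}
Every subsequence has a further subsequence along which, for some $\sigma\in(0,\infty)$ and every $T$, the rescaled $S$ converges in law to $\sigma\mathcal S$ for the norm $\|\cdot\|_T$.
\end{lemma}

It is enough to prove the proposition along such a subsequence.

\subsection{Comparison with a reflected Gaussian interface}

\textbf{The reference process.} On a cycle of $\lfloor\Lambda N^2\rfloor$ sites, let $\phi$ be the stationary diffusion with normal reflection in the unit cube,
\[
d\phi=\Delta\phi\,dt+\frac\sigma N\,d\mathsf B+dl^0-dl^1 .
\]
Here the $\mathsf B(\cdot,y)$ are independent Brownian motions, and $l^i(\cdot,y)$ increases only where $\phi=i$. We extend $\phi$ periodically to $\Z$. This is a reflected gradient diffusion, and its invariant density on the cube is proportional to
\[
\exp\Big(-\frac{N^2}{\sigma^2}\sum_y\big(\phi(y+1)-\phi(y)\big)^2\Big).
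\]
So the stationary profile is a Brownian loop of duration $\vartheta=\Lambda\sigma^2/2+o(1)$, sampled on a grid and conditioned to lie in $[0,1]$ on that grid. For fixed $\Lambda$, it converges to the loop conditioned to stay in $[0,1]$. The one-point density of this loop is proportional to the diagonal of the Dirichlet heat kernel,
\[
2\sum_{n\geq1}e^{-n^2\pi^2\vartheta/2}\sin^2(n\pi u).
\]
As $\Lambda\to\infty$, the first term dominates. We can therefore let $\Lambda=\Lambda_N\to\infty$ so slowly that, at any fixed time,
\begin{equation}\label{eq:phi}
\phi(0)\to U\text{ in law},\qquad\sup_{|y|\leq N^{3/2}}\E|\phi(y)-\phi(0)|\to0 .
\end{equation}
Let $S'=(\sigma/N)\int_0^th_{t-s}*d\mathsf B$. This field is Gaussian. Convergence of covariances and Kolmogorov's criterion show that, after rescaling, it also converges to $\sigma\mathcal S$. We may thus couple the particle system and $\phi$ so that $\|S-S'\|_T\to0$ in probability.

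\head{A maximum principle.} Suppose that $dw=\Delta w\,dt+d\mathsf k$, where each $\mathsf k(\cdot,y)$ has locally bounded variation. From $(t,y)$, run an independent random walk with generator $\Delta$ backward in time. Write $\mathbf P,\mathbf E$ for its law and expectation. The value of $w$ at the walker, plus the increments of $\mathsf k$ that it has passed, is a martingale. So if the walk is stopped before it passes an increase of $\mathsf k$, then
\begin{equation}\label{eq:max}
w(t,y)\leq\mathbf E\,w(\text{stopping point}).
\end{equation}
We also note that, for $|y|\leq N^2$ and $t\leq TN^4$, the supremum of $|F|$ along the walk has mean at most $C_T\|F\|_T$.

\head{The walk meets the upper wall.} Fix an integer $n\geq1$ and a site $y$. Let $S''$ be defined as $S'$, but started at time $(n-1)N^4$. Rescale it with origin $((n-1)N^4,y)$, and let $E(n,y)$ be the event that $\|S''-2\tau\|_1<\delta$.

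The function $(\tau,v)\mapsto2\tau$ belongs to the support of $\sigma\mathcal S$. Indeed, it is the limit of the Cameron--Martin functions with sources $2\cdot\one_{\{|v|\leq j\}}$, as $j\to\infty$. Hence $\Prob(E(n,y))\geq c_\delta>0$ for large $N$. These events are independent for different $n$.

Apply \eqref{eq:max} to $S''-\phi$ from the point $(nN^4,y)$. Stop the walk when it meets $\{\phi=1\}$, or when its rescaled time $\tau$ reaches $0$. On $E(n,y)$ we obtain
\[
\phi(nN^4,y)\geq\mathbf E\big[(\phi+2-2\tau)(\text{stopping point})\big]-C\delta\geq1-C\delta .
\]
Choose $\delta$ so that $C\delta\leq\eps$. Now start a walk at time $TN^4$, and condition on its positions at the times $nN^4$. It follows that
\begin{equation}\label{eq:kill}
\E\,\mathbf P\big(\text{the walk avoids }\{\phi\geq1-\eps\}\text{ until time }0\big)\leq(1-c_\delta)^T .
\end{equation}

\head{Conclusion.} By \eqref{eq:X}, the function $w=(X-S)-(\phi-S')$ solves the heat equation with source
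\[
(\beta N)^{-1}(dY^a-dY^b)-dl^0+dl^1 .
\]
On the event \eqref{eq:walls}, the positive terms act only where $X\leq\eps$ or $\phi=1$. In both cases $X-\phi\leq\eps$.

Apply \eqref{eq:max} from $(TN^4,y)$, with $|y|\leq N^2$. Stop the walk when it meets $\{X-\phi\leq2\eps\}$, reaches time $0$, or leaves $[-N^{10},N^{10}]$. The last possibility makes a negligible contribution, and the jumps of $X$ in time cause an error $O(1/N)$. By \eqref{eq:walls}, the walk stops no later than its first visit to $\{\phi\geq1-\eps\}$. Hence, on the event \eqref{eq:walls},
\[
(X-\phi)(TN^4,y)\leq2\eps+C_T\|S-S'\|_T+C\,\mathbf P\big(\text{the walk avoids }\{\phi\geq1-\eps\}\big)+o(1).
\]
The same argument with the lower wall bounds $\phi-X$. As $X$ and $\phi$ are bounded, \eqref{eq:kill} gives
\[
\limsup_{N\to\infty}\ \sup_{|y|\leq N^2}\E\,|X-\phi|(TN^4,y)\leq4\eps+C(1-c_\delta)^T .
\]
Both processes are stationary. Let $T\to\infty$ and then $\eps\to0$. The proposition follows from \eqref{eq:phi}.\hfill$\square$

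\appendix
\section{The boundary currents: proof of Lemma \ref{lem:noise}}\label{sec:noise}

For deterministic $\varphi(t,y)$, write $I(\varphi)=\sum_y\int\varphi\,dI$ and $|\varphi|_2^2=\sum_y\int\varphi^2dt$. For a space-time rectangle $\mathcal R$, write $I(\mathcal R)=I(\one_{\mathcal R})$.

\head{Moments.} We claim that
\begin{equation}\label{eq:mom}
\|I(\varphi)\|_{L^n}\leq C_n(|\varphi|_2+|\varphi|_\infty).
\end{equation}
It suffices to show that $\E e^{I^a(\varphi)}\leq e^{C|\varphi|_2^2}$ on cylinders when $|\varphi|\leq1$. Indeed, $I^b$ is symmetric to $I^a$, and the slab is a limit of cylinders.

Let $\mathcal L_\varphi$ be the Feynman--Kac generator of this exponential moment. For a function $G$, let $G_0^y,G_1^y$ be its values when the site $(1,y)$ is set to $0$ or $1$. In $L^2(\nu_\lambda)$, the quantity $\nu_\lambda(G\mathcal L_\varphi G)-\nu_\lambda(G\mathcal LG)$ equals
\[
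\sum_y\Big(\lambda(1-\lambda)\big[p(e^\varphi-1)+q(e^{-\varphi}-1)\big]\nu_\lambda(G_0^yG_1^y)-\varphi f_*\|G\|^2\Big).
\]
Each term is at most $C|\varphi|\,\|G\|\,\|G_1^y-G_0^y\|+C\varphi^2\|G\|^2$. By invariance of $\nu_\lambda$,
\[
\nu_\lambda(G\mathcal LG)\leq-c_0\sum_y\|G_1^y-G_0^y\|^2 .
\]
Hence $\nu_\lambda(G\mathcal L_\varphi G)\leq C\sum_y\varphi^2\|G\|^2$, and Gronwall's lemma proves the claim.

\head{Locality.} Take a cylinder of polynomial width, with both reservoirs at a density $\rho$ in a compact subset of $(0,1)$. The logarithmic Sobolev inequality for $\nu_\rho$ bounds the relative entropy by a constant times the Dirichlet form of single-site flips. A flip can be carried out at the left reservoir, using $O(N)$ exchanges along its line. So the entropy is at most $CN^2$ times its dissipation, and is negligible after time $N^3$. By monotonicity, any two initial configurations then lead w.o.p. to the same state.

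Let $\mathcal R=[t_1,t_2]\times[y_1,y_2]$ have polynomial size. Form a cylinder from the lines within distance $N^{7/4}$ of $[y_1,y_2]$, and start $\xi^a,\xi^b$ empty on it at time $t_1-N^3$. At each $t\in[t_1,t_2]$, these processes agree w.o.p. with the slab processes on the lines in $[y_1,y_2]$. To see this, compare both with the cylinder process started from the slab state at time $t-N^3$, using Lemma \ref{lem:basic}(iv) and the previous paragraph. Consequently $I(\mathcal R)$ equals, up to an error negligible in every $L^n$, a function of the clocks of this cylinder during $[t_1-N^3,t_2]$.

\head{Gaussian limit.} Fill space-time with rectangles of duration $N^{7/2}$ and width $\lfloor N^{15/8}\rfloor$, separated by corridors of duration $N^3$ and width $\lceil3N^{7/4}\rceil$. By locality, the values of $I$ on these rectangles are centered and i.i.d., up to negligible errors. By \eqref{eq:mom}, their variance per unit area is bounded, and their fourth moment is at most $C$ times the squared area. Pass to a subsequence along which the variance per unit area converges to some $\sigma_0^2$.

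Let $\varphi$ be a compactly supported step function of the rescaled variables. By \eqref{eq:mom}, the corridors do not contribute to the limit of $N^{-3}I(\varphi)$. Lyapunov's theorem gives
\[
N^{-3}I(\varphi)\longrightarrow\sigma_0\int\varphi\,d\mathcal W
\]
in law, with convergence of variances. The rescaled kernel $N^2h$ converges to the heat kernel in $L^2([0,T]\times\R)$. By \eqref{eq:mom}, the part of $S$ due to $I$ therefore converges to $\sigma\mathcal S$ in finite-dimensional distributions, with $\sigma=\sigma_0/\beta$.

The integral $\int_0^th_{t-s}*dM$ has bounded jumps, and bracket at most $CN\int_0^\infty\sum_y|\nabla h_s|^2ds\leq CN$. So the part of $S$ due to $M$ is $O(N^{-1/2})$ in every $L^n$.

\head{Nondegeneracy.} Let $\mathcal R=[0,N^4]\times[1,N^2]$, and compute $I(\mathcal R)$ on its cylinder as above. Change the law of the marks at the left reservoir by moving mass $N^{-3}$ uniformly from $(\lambda_a,\lambda_b)$ to $(0,\lambda_a)$. The mean number of marks is $O(N^6)$, so this change of measure has a density bounded in $L^2$.

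The law of $\xi^b$ is unchanged. The process $\xi^a$ now has reservoirs $(\lambda+N^{-3},\lambda)$, and is dominated by the process with both reservoirs at $\lambda+N^{-3}$. The left inflow is a decreasing function of the configuration, so its mean rate is at least $f(\lambda+N^{-3})-\negl$. The new mean of $N^{-3}I(\mathcal R)$ is thus at most $-f'(\lambda)+o(1)$. The Schwarz inequality gives $\sigma_0\geq c_0f'(\lambda)>0$.

\head{Tightness.} By \eqref{eq:mom}, the bound on $M$ and the usual heat kernel estimates,
\[
\|S(t,y)-S(t',y')\|_{L^n}\leq\frac{C_n}N\big(|t-t'|^{1/4}+|y-y'|^{1/2}+N^{1/2}\big).
\]
Let $\tilde S$ be the bilinear interpolation of $S$ from the grid $N^2\Z\times N\Z$. On this grid the last term is absorbed by the others. So Kolmogorov's criterion applies to the rescaled $\tilde S$, with moment bounds on its supremum that are uniform over unit intervals of $v$.

At each point, $S-\tilde S$ is $O(N^{-1/2})$ in every $L^n$. A union bound on the grid $N^{-2}\Z\times\Z$, and Poisson bounds on the number of rings between its times, show that the supremum of $|S-\tilde S|$ on each rescaled unit cell has mean $O(N^{-1/4})$. Summing over cells with the weight $e^{-|v|}$ gives convergence for the norm $\|\cdot\|_T$.\hfill$\square$

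\end{document}
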